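\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Po}{\mathcal{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\1}{\mathbf{1}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}

\begin{document}
\title{\bf Sharp and coarse thresholds\\ in random geometric graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X_1,\ldots,X_n$ be independent uniform points in $[0,1]^d$, $d\ge2$, with an edge between any two that are at most $r$ apart. Given a monotone graph property, let $R_n$ be the least $r$ at which it holds, and let $\rho_n$ be the median of $R_n$. We show that $R_n/\rho_n\to1$ in probability unless, for some integer $k\ge2$, $\rho_n$ is of order $n^{-k/(d(k-1))}$ along a subsequence. Coarse thresholds occur at each of these scales, and they are always caused by subgraphs of bounded size. These are geometric counterparts of theorems of Friedgut--Kalai and Friedgut, and we also obtain a counterpart of the Bollob\'as--Thomason theorem. Finally, the widest possible window between the $\eps$- and $(1-\eps)$-quantiles of $R_n$ has order $(\log(1/\eps)/n)^{1/d}$. This closes the gap between the upper and lower bounds of Goel, Rai and Krishnamachari.
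\end{abstract}

\section{Introduction}

The subject of this paper is the following \emph{threshold} problem. Scatter $n$ points independently and uniformly over the unit cube in $\R^d$, and join two of them whenever their distance is at most $r$. Choose any graph property that cannot be destroyed by adding edges. By how much must $r$ grow to raise the probability of the property from nearly $0$ to nearly $1$? If a factor $1+o(1)$ suffices, the threshold is called \emph{sharp}, and otherwise \emph{coarse}.

For the Erd\H{o}s--R\'enyi graph with edge probability $p$, three general theorems answer the corresponding question. Bollob\'as and Thomason \cite{BT} showed that a constant factor always suffices. Friedgut and Kalai \cite{FK} showed that thresholds with $p=n^{-o(1)}$ are sharp. Friedgut \cite{Fri} showed that coarse thresholds come from bounded subgraphs. These theorems rest on the independence of the edges, which the geometric model lacks. There, many individual thresholds have been analysed (see \cite{Pen}), but much less is known in general.

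For $d=1$, McColm \cite{McC} proved that a constant factor always suffices, and that thresholds far above the connectivity threshold are sharp. For $d\ge2$, the best general result we know is that of Goel, Rai and Krishnamachari \cite{GRK}. They bounded the width of the threshold window of every monotone property by
\begin{equation}\label{e:GRK}
O\big(n^{-1/2}(\log n)^{3/4}\big)\ \text{ if } d=2,\qquad
O\big(n^{-1/d}(\log n)^{1/d}\big)\ \text{ if } d\ge3,
\end{equation}
and gave a property whose window has width of order at least $n^{-1/d}$. This leaves two problems open. The first is to close the gap between these bounds. The second is to decide which thresholds are sharp: \eqref{e:GRK} implies sharpness only when the mean degree is much larger than $\log n$ (or $(\log n)^{3/2}$ in the plane), so it says nothing about sharpness at or below the connectivity scale. The proof of \eqref{e:GRK} matches two independent samples using short edges. It cannot give more, since \eqref{e:GRK} is the true order of the longest edge in the best such matching \cite{LS,SY}.

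A related question concerns properties preserved by adding \emph{vertices}, with the intensity of the points as the parameter. Bradonji\'c and Perkins \cite{BP} characterised coarse thresholds in that setting. Their theorem does not cover edge-monotone properties as the radius varies. See \cite{Per} for a survey of the search for general threshold theorems.

One motivation comes from wireless networks, where $r$ is the transmission range. A sharp threshold means that a small relative increase in range makes an unreliable feature of the network reliable. A general theorem gives this conclusion even when the location of the threshold is unknown.

We settle both problems for every $d\ge2$. Part of our argument resembles the treatment of two-sample coverage by Higgs, Penrose and Yang \cite{HPY}. They hold one sample fixed and probe it with a second, so that a threshold is governed by the volume of a random set, namely the set of places where a point of the second sample would change the outcome. In their problem this is the vacant set of the first sample. A similar set arises for an arbitrary monotone property. The relevant set is then unknown, but it can be arranged to \emph{avoid} the vacant set, and this turns out to be enough.

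Here is the setting in detail. Fix $d\ge2$ and put $A:=[0,1]^d$. Let $X_1,X_2,\ldots$ be independent and uniform on $A$, and $\X_n:=\{X_1,\ldots,X_n\}$. With $(Z_t)_{t\ge0}$ an independent unit rate Poisson counting process, $\Po_t:=\X_{Z_t}$ is a Poisson process of intensity $t$ on $A$. For finite $\X\subset\R^d$, the graph $G(\X,r)$ has vertex set $\X$ and an edge between each pair of points at Euclidean distance at most $r$.

For each $n\ge2$, let $\M_n$ be a \emph{monotone property}: a family of $n$-vertex graphs that is closed under isomorphism and under adding edges, and that contains the complete graph but not the edgeless graph. No relation between different values of $n$ is assumed. Define
\begin{gather*}
R_n:=\min\{r\ge0: G(\X_n,r)\in\M_n\},\qquad p_n(r):=\Pr[R_n\le r],\\
\rho_n(u):=\min\{r: p_n(r)\ge u\}\quad(0<u<1),\qquad \rho_n:=\rho_n(1/2).
\end{gather*}
Since $R_n$ is one of the interpoint distances, $p_n$ is continuous, and so $p_n(\rho_n(u))=u$.

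We write $B(x,r)$ for a closed ball, $\theta_d$ for the volume of the unit ball, $|D|$ for the volume of $D$, and $\X(D)$ for the number of points of $\X$ in $D$. The abbreviation \emph{whp} means with probability tending to $1$ as $n\to\infty$. The letters $c,C$ denote positive constants that may change between occurrences and never depend on $n$ or $\M_n$.

\section{Statement of results}

Given positive radii $(r_n)$, set
\[
\lambda=\lambda_n:=nr_n^d,\qquad \mu_j=\mu_{j,n}:=n\lambda^{j-1}=n^jr_n^{d(j-1)}\quad(j\in\N).
\]
For small $r_n$, the mean degree has order $\lambda$, and the expected number of connected $j$-point sets has order $\mu_j$. We call $(r_n)$ \emph{non-critical} if $|\log\mu_{k,n}|\to\infty$ for every fixed $k\ge2$. This holds whenever $\lambda_n\ge n^{-o(1)}$.

\begin{theo}[Sharpness away from the critical scales]\label{t:sharp}
Suppose $(r_n)$ is non-critical and $\liminf_n p_n(r_n)>0$. Then $p_n(sr_n)\to1$ for every $s>1$. In particular, if $(\rho_n)$ is non-critical, then $R_n/\rho_n\to1$ in probability.
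\end{theo}

\noindent{\bf Remarks.}
1. None of the excluded scales can be admitted. Suppose $\mu_k\to\mu\in(0,\infty)$, and let $\M_n$ be the property of having a component with at least $k$ vertices. By Lemma \ref{l:Po}, $p_n(sr_n)\to1-\exp(-\gamma\mu s^{d(k-1)})$ for some $\gamma>0$ and all $s>0$. This threshold is coarse.

2. Suppose every graph in $\M_n$ has a component with at least $k_n$ vertices, where $k_n\to\infty$. Then $(\rho_n)$ is non-critical by Lemma \ref{l:Po}(a), so the threshold is sharp. Examples are containing a given connected graph of growing order, and having chromatic number at least $k_n$.
\medskip

At a critical scale, every monotone property is close to a local one.

\begin{theo}[Structure at the critical scales]\label{t:local}
Suppose $k\ge2$ and $\mu_k\to\mu\in(0,\infty)$, and let $s>1$. There are families $\cH_n$ of graphs, all of whose components have exactly $k$ vertices, such that the property $\cL_n$ of containing a copy of some member of $\cH_n$ satisfies
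\begin{equation}\label{e:local}
\Pr[G(\X_n,r_n)\in\M_n\setminus\cL_n]\to0,\qquad
\Pr[G(\X_n,sr_n)\in\cL_n\setminus\M_n]\to0 .
\end{equation}
\end{theo}

Here $\cH_n$ may be empty, or may contain the graph with no vertices. The expected number of connected $k$-point sets is bounded. So by Markov's inequality, discarding the members of $\cH_n$ with more than $M$ components increases the first probability in \eqref{e:local} by only $O(1/M)$, and does not increase the second.

\begin{theo}[Existence of thresholds]\label{t:BT}
For every integer $m\ge2$ and every sequence $(r_n)$,
\begin{equation}\label{e:BT}
1-p_n(m^{1/d}r_n)\le(1-p_n(r_n))^m+o(1).
\end{equation}
\end{theo}

As the sequences are arbitrary, the error term is uniform over properties and radii. Hence $\rho_n(1-\eps)\le C(\eps)\rho_n(\eps)$ for all large $n$ and all monotone properties. The property of having an edge gives asymptotic equality in \eqref{e:BT}.

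We turn to the absolute width of the window.

\begin{theo}[The widest window]\label{t:width}
There are positive constants $c,C,\eps_0$, depending only on $d$, such that for every $n$, every monotone property and every $\eps\in(0,1/2)$,
\begin{equation}\label{e:width}
\rho_n(1-\eps)-\rho_n(\eps)\le C\Big(\frac{\log(1/\eps)}{n}\Big)^{1/d}.
\end{equation}
For the property of being complete and $e^{-n}\le\eps\le\eps_0$, the left side is at least $c(\log(1/\eps)/n)^{1/d}$.
\end{theo}

The upper bound is a case of a concentration inequality that involves no graphs.

\begin{theo}[Concentration in the bottleneck metric]\label{t:conc}
Let $D\subset\R^d$ be bounded, open and connected, with Lipschitz boundary. Let $\nu$ be a probability measure on $D$ with density bounded away from $0$ and $\infty$. There is $c=c(D,\nu)>0$ with the following property. Suppose $F:D^n\to\R$ is symmetric and
\begin{equation}\label{e:Lip}
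|F(x_1,\ldots,x_n)-F(y_1,\ldots,y_n)|\le\max_i\|x_i-y_i\| .
\end{equation}
If $s_0$ is a median of $F$ under $\nu^{\otimes n}$, then for all $t>0$ each of the events $\{F>s_0+t\}$ and $\{F<s_0-t\}$ has probability at most $\frac12\exp(-cnt^d)$.
\end{theo}

\noindent{\bf Remarks.}
1. Bounding the fluctuations of $F$ by the $\infty$-transport distance between the sample and $\nu$ gives only the orders in \eqref{e:GRK}; see \cite{GTS}.

2. Theorem \ref{t:conc} applies to the two-sample $k$-coverage threshold of \cite{HPY}, conditionally on the points to be covered, however many there are and for any $k\le n$. Covering a single point once shows that the exponent $nt^d$ has the right order.
\medskip

The proofs are organised according to the size of $\lambda$. When $\lambda\to\infty$ we use Theorem \ref{t:conc}. To prove it, we reveal the points one at a time and regard the unrevealed points as a second sample. By symmetry, each of them carries only a small share of the remaining entropy, while the Sobolev inequality bounds that share in terms of a gradient.

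When $\lambda$ is polynomially small, all components have bounded size, and we count them by the Chen--Stein method.

The delicate range lies in between, where $\lambda$ is bounded and
\begin{equation}\label{e:kappa}
\kappa=\kappa_n:=\frac{\log n}{\log(2+1/\lambda)}
\end{equation}
tends to infinity. This includes the percolation regime. Here we add a second sample of about $\delta n$ points and estimate its effect in two ways. By an inequality of Talagrand, it drives the probability of the property to $1$ once $\delta$ exceeds roughly $1/\kappa$. On the other hand, an extra point has no effect if it falls in the vacant set of the first sample, and that set fills a fixed fraction of every cube of side about $\kappa^{1/d}r_n$. It follows that the second sample can be traded for a small relative increase of the radius when $\delta\ll\kappa^{-1/d}$. Since $d\ge2$, the choice $\delta=\kappa^{-3/4}$ meets both requirements.

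Several ingredients have precedents. The Lipschitz property of $R_n$, and completeness as an extremal example, come from \cite{GRK}. Trading one parameter against another is in the spirit of Aizenman and Grimmett \cite{AG}. Bollob\'as and Riordan \cite{BR} discretised a Poisson process in order to apply a sharp threshold theorem. Using translations to make all influences small is an idea of Benjamini, Kalai and Schramm \cite{BKS}.

\section{Preparatory results}

\subsection{Geometrical lemmas}

We first extend $R_n$ to point sets of any size. For a graph $\Gamma$, let $\Gamma^\circ$ be $\Gamma$ with its isolated vertices deleted. With $n$ fixed, and for finite $\X\subset\R^d$, define
\begin{equation}\label{e:defR}
R(\X):=\min_{\Gamma\in\M_n}\ \min_{\iota}\ \max_{uv\in E(\Gamma)}\|\iota(u)-\iota(v)\|,
\end{equation}
where $\iota$ runs over injections of the vertex set of $\Gamma^\circ$ into $\X$, and $\min\emptyset:=\infty$. Coincident points are treated as distinct vertices.

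\begin{lemm}\label{l:R}
We have $R(\X_n)=R_n$. Moreover:
\begin{itemize}
\item[(a)] $R$ is translation invariant, and does not increase when points are added or when $\X$ is scaled down.
\item[(b)] Moving each point by at most $b$ changes $R$ by at most $2b$ (or leaves it infinite).
\item[(c)] If $\X(B(x,s))=0$, then $\min(R(\X\cup\{x\}),s)=\min(R(\X),s)$.
\end{itemize}
\end{lemm}

\begin{proof}
An injection of the vertices of $\Gamma^\circ$ into $\X_n$ extends to a bijection from the vertices of $\Gamma$. So $R(\X_n)\le r$ if and only if $G(\X_n,r)$ has a spanning subgraph in $\M_n$, which gives the first assertion. Parts (a) and (b) are immediate from \eqref{e:defR}. For (c), every vertex of $\Gamma^\circ$ lies on an edge, so an injection that uses $x$ produces an edge longer than $s$.
\end{proof}

\begin{lemm}\label{l:Poinc}
Let $Q$ be a cube of side $\ell$, and let $u:Q\to[0,\infty)$ be Lipschitz and vanish on a set of volume at least $c_1|Q|$. Then $\int_Qu\le C(d,c_1)\,\ell\int_Q\|\nabla u\|$.
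\end{lemm}

\begin{proof}
Let $\bar u$ be the average of $u$ over $Q$. By the Poincar\'e inequality, $c_1|Q|\bar u\le\int_Q|u-\bar u|\le C(d)\,\ell\int_Q\|\nabla u\|$.
\end{proof}

We shall also use the following observation. If $F$ satisfies \eqref{e:Lip}, it is differentiable almost everywhere, and moving every $x_i$ at unit speed in the direction of $\nabla_iF$ shows that
\begin{equation}\label{e:grad}
\sum_i\|\nabla_iF\|\le1\quad\text{almost everywhere}.
\end{equation}

\subsection{Functional inequalities}

Let $D$ and $\nu$ be as in Theorem \ref{t:conc}, and set $\alpha:=d/(d-1)\in(1,2]$. The Sobolev--Poincar\'e inequality (see \cite{Maz}) states that for Lipschitz $w:D\to\R$,
\begin{equation}\label{e:Sob}
\Big\|w-\int w\,d\nu\Big\|_{L^\alpha(\nu)}\le C\int\|\nabla w\|\,d\nu .
\end{equation}
Put $\Phi(u):=u\log u$, with $\Phi(0):=0$. Since $1<\alpha\le2$, we have $\Phi(u)-u+1\le C|u-1|^\alpha$ for all $u\ge0$. Hence every Lipschitz probability density $w$ with respect to $\nu$ satisfies
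\begin{equation}\label{e:entSob}
\Big(\int\Phi(w)\,d\nu\Big)^{1-1/d}\le C\int\|\nabla w\|\,d\nu .
\end{equation}

\begin{prop}[Entropy bound for symmetric functions]\label{p:ent}
Let $f:D^n\to[0,1]$ be symmetric and Lipschitz, and suppose $a:=\E f\in(0,1/2]$, where expectations are under $\nu^{\otimes n}$. Then, with $C=C(D,\nu)$,
\[
\E\Phi(f)+\tfrac12a\log(1/a)\le C\Big(\frac{\log(1/a)}{n}\Big)^{1/d}\,\E\sum_{i=1}^n\|\nabla_if\| .
\]
\end{prop}

\begin{proof}
Let $\cF_i$ be generated by the first $i$ coordinates, and let $M_i:=\E[f\mid\cF_i]$, viewed as a Lipschitz function of those coordinates. Let $\tau$ be the first $i$ with $M_i\le a^5$, or $\tau:=n$ if there is none. On the $\cF_{i-1}$-measurable event $\{\tau\ge i\}$ we have $M_{i-1}>a^5$, and there we define
\[
w_i(x):=M_i(x_1,\ldots,x_{i-1},x)/M_{i-1},\qquad H_i:=\int\Phi(w_i)\,d\nu\ge0 .
\]
Since $w_i$ is a probability density, $\E[\Phi(M_i)-\Phi(M_{i-1})\mid\cF_{i-1}]=M_{i-1}H_i$ on this event. Therefore
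\begin{equation}\label{e:chain}
\E\Phi(M_\tau)-\Phi(a)=\sum_{i=1}^n\E\big[M_{i-1}H_i\1\{\tau\ge i\}\big].
\end{equation}
Either $M_\tau\le a^5$ or $M_\tau=f$. Also $\Phi$ is non-positive on $[0,1]$ and decreasing on $[0,1/e]$. In both cases, then, $\Phi(M_\tau)\ge\Phi(f)+\Phi(a^5)$. As $5a^4<1/2$, the left side of \eqref{e:chain} is at least $\E\Phi(f)+\frac12a\log(1/a)$.

We bound $H_i$ in two ways. First, fix $x_1,\ldots,x_{i-1}$ with $\tau\ge i$, and put $j:=n-i+1$. As a function of the remaining $j$ coordinates, $g:=f/M_{i-1}$ is a probability density bounded by $a^{-5}$. By symmetry, each of its one-coordinate marginals equals $w_i$. The relative entropy of $g$ with respect to the product of its marginals is non-negative, so
\begin{equation}\label{e:share}
jH_i\le\int\Phi(g)\,d\nu^{\otimes j}\le5\log(1/a).
\end{equation}
Second, \eqref{e:entSob} gives $M_{i-1}H_i^{1-1/d}\le C\,\E[\,\|\nabla_if\|\mid\cF_{i-1}]$ almost surely on $\{\tau\ge i\}$. By symmetry again,
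\begin{equation}\label{e:share2}
\E\big[M_{i-1}H_i^{1-1/d}\1\{\tau\ge i\}\big]\le\frac Cn\,\E\sum_{l=1}^n\|\nabla_lf\| .
\end{equation}
In \eqref{e:chain}, write $H_i=H_i^{1/d}H_i^{1-1/d}$, and apply \eqref{e:share} to the first factor and then \eqref{e:share2}. The result follows because $\sum_{j=1}^nj^{-1/d}\le2n^{1-1/d}$.
\end{proof}

Now let $\Pr_q$ be the law of independent Bernoulli$(q)$ variables $\omega_v$. For a function $f$ of finitely many of them, let $\Delta_vf$ be $f$ minus its average over $\omega_v$. Talagrand \cite[Theorem 1.5]{Tal} proved that, for an absolute constant $C$,
\begin{equation}\label{e:Tal}
\Var_qf\le C\log\frac{2}{q(1-q)}\ \sum_v\frac{\|\Delta_vf\|_2^2}{\log\big(e\|\Delta_vf\|_2/\|\Delta_vf\|_1\big)},
\end{equation}
where terms with $\Delta_vf=0$ are omitted. We take the index set to be $\Z^d\times\{1,\ldots,J\}$, and define the shift $\sigma$ by $(\sigma\omega)_{i,l}:=\omega_{i+e_1,l}$, where $e_1$ is the first coordinate vector.

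\begin{lemm}[Nearly shift-invariant functions]\label{l:shift}
Let $f$ be an increasing $[0,1]$-valued function of finitely many $\omega_v$. Suppose $|f\circ\sigma-f|\le1/m$ everywhere, where $m\ge64$. Then for $0<q\le1/2$ and an absolute constant $C$,
\[
\Var_qf\le\frac{C\,q\log(1/q)}{\log m}\,\frac{d}{dq}\E_qf .
\]
\end{lemm}

\begin{proof}
Let $c_v:=\Cov_q(f,\omega_v)\ge0$. Since $\Pr_q$ is shift invariant, $|c_{i+je_1,l}-c_{i,l}|\le j/m$ for $j\ge0$. By Bessel's inequality $\sum_vc_v^2\le1$. So for every $(i,l)$ there is an integer $j\in[0,m^{2/3}]$ with $c_{i+je_1,l}\le m^{-1/3}$. Thus $c_v\le2m^{-1/3}\le m^{-1/6}$ for all $v$.

Let $D_vf\in[0,1]$ be the increase in $f$ when $\omega_v$ changes from $0$ to $1$. Then $\Delta_vf=(\omega_v-q)D_vf$ and $c_v=q(1-q)\E_qD_vf$. Consequently
\[
\|\Delta_vf\|_1=2c_v,\qquad\|\Delta_vf\|_2^2\le c_v,\qquad\sum_vc_v=q(1-q)\frac d{dq}\E_qf .
\]
The function $x\mapsto x^2/\log(ex/b)$ increases on $[b,\infty)$. So the term indexed by $v$ in \eqref{e:Tal} is at most $c_v/\log(e/(2\sqrt{c_v}))\le12c_v/\log m$. Now sum over $v$.
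\end{proof}

\section{Probability approximations}

In the first three lemmas of this section we fix $\eta\in(0,1]$ and $\Lambda<\infty$, write $r$ for $r_n$, and assume that
\begin{equation}\label{e:mid}
\lambda\le\Lambda,\qquad\kappa\to\infty,
\end{equation}
with $\kappa$ given by \eqref{e:kappa}. Constants may depend on $d$, $\eta$ and $\Lambda$. Note that $\kappa\le2\log n$, and that $r^{-d}=n/\lambda\le n^2$ for large $n$. We set $\delta:=\kappa^{-3/4}$. Since $\delta^2n\to\infty$, Chebyshev's inequality gives
\begin{equation}\label{e:dePo}
\Po_{(1-\delta)n}\subset\X_n\subset\Po_{(1+\delta/2)n}\quad\text{whp}.
\end{equation}
Define the \emph{vacant set}
\[
V_t:=\{x\in A:\Po_t(B(x,3r))=0\}.
\]

\begin{lemm}[The vacant set is spread out]\label{l:vac}
There are constants $c_1,C>0$ such that, for large $n$, the cube $A$ can be divided into congruent cubes of side $\ell\le C\kappa^{1/d}r$ with the following property. For each $t\le2n$, with probability at least $1-n^{-2}$, every one of these cubes $Q$ satisfies $|Q\cap V_t|\ge c_1|Q|$.
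\end{lemm}

\begin{proof}
Let $K$ be a constant to be chosen. Since $\kappa^{1/d}r\to0$, we can take $\ell\in[K\kappa^{1/d}r,2K\kappa^{1/d}r]$ with $1/\ell\in\N$. For large $n$, each cube $Q$ contains $N$ balls of radius $4r$ with disjoint interiors, where
\[
N:=\lfloor\ell/(8r)\rfloor^d\ge(\ell/(16r))^d\ge(K/16)^d\kappa .
\]
These balls meet $\Po_t$ independently, each with probability at most $1-e^{-b\lambda}$, where $b:=2\cdot4^d\theta_d$. There is a constant $c_2>0$ such that
\[
1-e^{-b\lambda}\le(2+1/\lambda)^{-c_2}\qquad\text{for all }\lambda\in(0,\Lambda],
\]
because the ratio of $-\log(1-e^{-b\lambda})$ to $\log(2+1/\lambda)$ is positive and continuous, and tends to $1$ as $\lambda\downarrow0$.

Choose $\zeta\in(0,1/2)$, depending only on $c_2$, so that an $N$-element set has at most $2^{c_2N/4}$ subsets of size at most $\zeta N$. The probability that at most $\zeta N$ of the balls are empty is then at most
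\[
2^{c_2N/4}(2+1/\lambda)^{-c_2N/2}\le(2+1/\lambda)^{-c_2N/4}\le n^{-(c_2/4)(K/16)^d}.
\]
We fix $K$ so that this is at most $n^{-4}$, and sum over the at most $n^2$ cubes. If a ball is empty, the concentric ball of radius $r$ lies in $V_t$. So we may take $c_1:=\zeta\theta_d16^{-d}$.
\end{proof}

\begin{lemm}[Trading a second sample for a larger radius]\label{l:trade}
Under \eqref{e:mid},
\[
p_n((1+2\eta)r)\ge\Pr\big[R(\Po_{(1+3\delta)n})\le(1+\eta)r\big]-o(1).
\]
\end{lemm}

\begin{proof}
Let $\phi$ be the continuous function that equals $1$ on $[0,(1+\eta)r]$, equals $0$ on $[(1+2\eta)r,\infty]$, and is linear in between. Put $g(\X):=\phi(R(\X))$ and $\psi(t):=\E g(\Po_t)$. Differentiating the series $\psi(t)=e^{-t}\sum_Nt^N\E g(\X_N)/N!$ gives
\[
\psi'(t)=\E\int_Au(x)\,dx,\qquad u(x):=g(\Po_t\cup\{x\})-g(\Po_t).
\]
Thus $u(x)$ is the effect of one point of a second sample placed at $x$. By Lemma \ref{l:R}, $u$ is Lipschitz, takes values in $[0,1]$, and vanishes on $V_t$.

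Let $n/2\le t\le2n$. On the event in Lemma \ref{l:vac}, we apply Lemma \ref{l:Poinc} in each cube. This gives
\[
\psi'(t)\le n^{-2}+C\kappa^{1/d}r\,\E\int_A\|\nabla u(x)\|\,dx .
\]
On configurations of any given size, $(\eta r/2)g$ is symmetric and satisfies \eqref{e:Lip}. Conditionally on $Z_t=N$, the last expectation is $\E\|\nabla_{N+1}g(X_1,\ldots,X_{N+1})\|$. By \eqref{e:grad} and symmetry, this is at most $2/(\eta r(N+1))$. Since $\E[1/(Z_t+1)]\le1/t$, we obtain $\psi'(t)\le C\kappa^{1/d}/n$. Hence
\[
\psi((1+3\delta)n)-\psi((1-\delta)n)\le C\kappa^{1/d-3/4}\to0 .
\]
By \eqref{e:dePo} and Lemma \ref{l:R}(a), $p_n((1+2\eta)r)\ge\psi((1-\delta)n)-o(1)$. Finally, $\psi((1+3\delta)n)$ is at least the probability in the statement.
\end{proof}

\begin{lemm}[A second sample is decisive]\label{l:boost}
Assume \eqref{e:mid}, and that $p_n(r)\ge\eps$ for some fixed $\eps>0$ and all large $n$. Then $R(\Po_{(1+3\delta)n})\le(1+\eta)r$ whp.
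\end{lemm}

\begin{proof}
{\it Step 1: discretisation.} Set
\[
h:=\lceil2\sqrt d/(\eta r)\rceil^{-1},\qquad J:=\lceil(\log n)^2\rceil,\qquad m:=\lceil n^{1/(2d)}\rceil .
\]
Then $h=\Theta(r)$ and $mh=O(n^{-1/(2d)})=o(\delta)$. The cells $Q_i:=h(i+[0,1)^d)$, $i\in\Z^d$, have diameter at most $\eta r/2$. Let $I$ index the cells contained in $[0,1)^d$, and cut every cell into $J$ slabs of equal volume. Given a Poisson process of intensity $t$ on all of $\R^d$, let $\omega_{i,l}$ indicate that the $l$th slab of $Q_i$ is occupied. Then $\omega$ has law $\Pr_{q(t)}$, where
\[
q(t):=1-\exp(-th^d/J).
\]
Write $|\omega_i|:=\sum_l\omega_{i,l}$. Call $j\in\Z$ \emph{good} for $\omega$ if there is a finite set $\X\subset[0,1)^d$ with
\[
R(\X)\le r\qquad\text{and}\qquad\X(Q_i)\le|\omega_{i+je_1}|\ \text{ for all }i\in I .
\]
Define
\[
f(\omega):=\max\big(\{0\}\cup\{1-|j|/m: j\text{ is good for }\omega\}\big).
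\]
This is an increasing function of finitely many coordinates. An integer $j$ is good for $\sigma\omega$ exactly when $j+1$ is good for $\omega$, so $|f\circ\sigma-f|\le1/m$. Thus Lemma \ref{l:shift} applies for large $n$. Put $q_0:=q((1+\delta)n)$ and $q_1:=q((1+2\delta)n)$. Both tend to $0$.

\smallskip\noindent{\it Step 2: $\E_{q_0}f\ge\eps/2$ for large $n$.} Let $t':=(1+\delta/2)n$ and $k_0:=\lceil\log n\rceil$. By \eqref{e:dePo}, $\Pr[R(\Po_{t'})\le r]\ge\eps-o(1)$. The counts $\Po_{t'}(Q_i)$, $i\in I$, are $O(n^2)$ independent Poisson variables with bounded mean, so whp none of them exceeds $k_0$.

As a function of $v=th^d$, the number of occupied slabs in a cell is a pure birth process with rate $1-y/J$ in state $y$. Until it reaches $k_0$, it therefore dominates a Poisson process of rate $1-k_0/J$. Since $k_0/J=o(\delta)$, we have $(1-k_0/J)(1+\delta)\ge1+\delta/2$ for large $n$. So we can couple $\Po_{t'}$ with $\omega$ of law $\Pr_{q_0}$ in such a way that
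\[
|\omega_i|\ge\min(\Po_{t'}(Q_i),k_0)\qquad\text{for all }i\in I .
\]
It follows that $0$ is good, and hence $f=1$, with probability at least $\eps-o(1)$.

\smallskip\noindent{\it Step 3: $\beta:=\Pr_{q_1}[f=0]$ tends to $0$.} For $q\in[q_0,q_1]$, monotonicity gives $\Pr_q[f=0]\ge\beta$ and $\E_qf\ge\eps/2$. So $\Var_qf\ge\beta\eps^2/4$. Integrating the inequality of Lemma \ref{l:shift} against $dq/q$, and using $0\le f\le1$, we get
\[
\frac{\beta\eps^2}{4}\log\frac{q_1}{q_0}\le\frac{C\log(1/q_0)}{\log n}.
\]
For $t\le2n$ and large $n$ we have $x:=th^d/J\le1$, and then $d\log q(t)/d\log t=x/(e^x-1)\ge1/2$. Hence $\log(q_1/q_0)\ge c\delta$. Also $q_0\ge c\lambda/J$, so $\log(1/q_0)=O(\kappa^{-1}\log n+\log\log n)$. Therefore
\[
\beta\eps^2=O\Big(\kappa^{-1/4}+\frac{\kappa^{3/4}\log\log n}{\log n}\Big),
\]
which tends to $0$ because $\kappa\to\infty$ and $\kappa\le2\log n$.

\smallskip\noindent{\it Step 4: return to the cube.} Generate $\omega$ from a Poisson process of intensity $(1+2\delta)n$ on $\R^d$, and let $\mathcal Y$ be its set of points in $[-mh,1+mh]^d$. By Step 3, whp some $j$ with $|j|<m$ is good. Let $\X$ witness this. Then $\X+jhe_1$ can be injected into $\mathcal Y$ with every point staying in its cell, so Lemma \ref{l:R} gives $R(\mathcal Y)\le(1+\eta)r$. Shrinking the larger cube onto $A$ does not increase $R$. It turns $\mathcal Y$ into a Poisson process on $A$ of intensity $(1+2\delta)(1+2mh)^dn$, which is at most $(1+3\delta)n$ for large $n$. Lemma \ref{l:R}(a) completes the proof.
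\end{proof}

We now drop \eqref{e:mid} and consider sparser graphs. Assume that, for some $k\ge2$,
\begin{equation}\label{e:sparse}
\lambda\to0,\qquad\mu_{k-1}\to\infty,\qquad\mu_k\to\mu\in[0,\infty).
\end{equation}
For a connected graph $\Gamma$ with $j\ge2$ vertices, let $N_\Gamma(s)$ be the number of components of $G(\X_n,sr_n)$ isomorphic to $\Gamma$, and put
\[
\gamma_\Gamma:=\frac1{j!}\int_{(\R^d)^{j-1}}\1\{G(\{0,u_2,\ldots,u_j\},1)\cong\Gamma\}\,du_2\cdots du_j .
\]
The next lemma is standard (see \cite[Chapter 3]{Pen}), and we include the short proof.

\begin{lemm}[Poisson approximation]\label{l:Po}
Assume \eqref{e:sparse}, and fix $s>0$.
\begin{itemize}
\item[(a)] Whp $G(\X_n,sr_n)$ has no component with more than $k$ vertices.
\item[(b)] If $\Gamma$ has $j$ vertices, $2\le j<k$, then $N_\Gamma(s)/\mu_j\to s^{d(j-1)}\gamma_\Gamma$ in probability. If $\gamma_\Gamma=0$, then $N_\Gamma(s)=0$ almost surely.
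\item[(c)] The vector $(N_\Gamma(s))$, indexed by the isomorphism types of connected $k$-vertex graphs, converges in total variation to a vector $\xi_s$ of independent Poisson variables with means $s^{d(k-1)}\mu\gamma_\Gamma$.
\end{itemize}
\end{lemm}

\begin{proof}
Let $S_j$ count the $j$-point subsets of $\X_n$ that induce a connected graph. Summing over spanning trees gives $\E S_j=O(\mu_j)$. Since $\mu_{k+1}=\lambda\mu_k\to0$, (a) follows.

Let $I_\Gamma$ count the $j$-point subsets that induce a copy of $\Gamma$. Given $X_1$, the probability that $\{X_1,\ldots,X_j\}$ does so is at most $j!\gamma_\Gamma(sr_n)^{d(j-1)}$, with equality unless $X_1$ is within $jsr_n$ of $\partial A$. That boundary layer has volume $O(r_n)$. So $\E I_\Gamma=(1+o(1))s^{d(j-1)}\gamma_\Gamma\mu_j$, and $I_\Gamma=0$ almost surely if $\gamma_\Gamma=0$. Also $0\le I_\Gamma-N_\Gamma(s)\le(j+1)S_{j+1}$, and the upper bound has mean $O(\lambda\mu_j)$.

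Indicators belonging to disjoint index sets are independent. Two distinct overlapping connected $j$-sets form a connected set with between $j+1$ and $2j-1$ points, so the expected number of such pairs is $O(\lambda\mu_j)$. Thus $\Var I_\Gamma=O(\mu_j)$, and Chebyshev's inequality gives (b).

For (c), take $j=k$ and one indicator for each pair (index set, type). Declare two indicators neighbours if their index sets meet. By the Chen--Stein bound \cite[Theorem 2]{AGG}, the total variation distance from this family to independent Poisson variables with the same means is at most $4(b_1+b_2)$. Here $b_1$ sums the products of the means over ordered pairs of neighbours, and $b_2$ sums the means of the products over ordered pairs of distinct neighbours. We have $b_1=O(\mu_k^2/n)$ and $b_2=O(\lambda\mu_k)$, and both tend to $0$. By (a), whp $I_\Gamma=N_\Gamma(s)$ for all $k$-vertex $\Gamma$, and (c) follows.
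\end{proof}

\section{Proof of theorems}

\subsection{Proof of Theorems \ref{t:conc} and \ref{t:width}}

\begin{proof}[Proof of Theorem \ref{t:conc}]
Let $\pi(s):=\Pr[F>s]$. Take $s\ge s_0$ such that $\pi(s)>0$ and $\pi$ is differentiable at $s$. For $b>0$, set $f_b:=\min((F-s)_+/b,1)$. Then $0<\E f_b\le\pi(s)\le1/2$, and by \eqref{e:grad},
\[
\E\sum_i\|\nabla_if_b\|\le\frac{\pi(s)-\pi(s+b)}{b}.
\]
As $b\downarrow0$ we have $f_b\to\1\{F>s\}$, so $\E f_b\to\pi(s)$ and $\E\Phi(f_b)\to0$. Proposition \ref{p:ent} therefore yields
\[
-\pi'(s)\ge c\,n^{1/d}\,\pi(s)\big(\log(1/\pi(s))\big)^{1-1/d}.
\]
Thus the non-decreasing function $U(s):=(\log(1/\pi(s)))^{1/d}$ has derivative at least $(c/d)n^{1/d}$ at almost every $s\ge s_0$ where it is finite. The increment of a non-decreasing function is at least the integral of its derivative, so
\[
U(s_0+t)\ge(\log2)^{1/d}+(c/d)n^{1/d}t .
\]
Hence $\log(1/\pi(s_0+t))\ge\log2+(c/d)^dnt^d$, which is the upper tail bound. For the lower tail, replace $F$ by $-F$.
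\end{proof}

\begin{proof}[Proof of Theorem \ref{t:width}]
By Lemma \ref{l:R}(b), Theorem \ref{t:conc} applies to $F=R/2$ on $D=(0,1)^d$. This gives \eqref{e:width}.

For completeness of the graph, $R_n$ is the diameter of $\X_n$. Suppose $x,y\in A$ and $\|x-y\|\ge\sqrt d-t$. Then each coordinate difference satisfies $|x_i-y_i|\ge|x_i-y_i|^2\ge1-2\sqrt d\,t$. So $x$ lies in a union of corner cubes of total volume at most $(4\sqrt d\,t)^d$. Define $t$ by
\[
(4\sqrt d\,t)^d=\frac{\log(1/\eps)}{2n}\le\frac12 .
\]
Since $1-v\ge e^{-2v}$ on $[0,1/2]$, the corner cubes are all empty with probability at least $\eps$. Hence $\rho_n(\eps)\le\sqrt d-t$.

Next let $u:=(2/n)^{1/d}$. The cubes $[0,u]^d$ and $[1-u,1]^d$ are both occupied with probability at least $1-2e^{-2}>1/2$. So $\rho_n(1-\eps)\ge\rho_n\ge\sqrt d(1-2u)$. The width is therefore at least $t-2\sqrt d\,u$, and this is at least $t/2$ when $\log(1/\eps)\ge4(16d)^d$.
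\end{proof}

\subsection{Proof of Theorem \ref{t:local}}

The hypothesis implies \eqref{e:sparse}. For later use we prove \eqref{e:local} under \eqref{e:sparse} alone, so $\mu=0$ is allowed.

Let $\cG_n$ be the set of $n$-vertex graphs that have no component with more than $k$ vertices, and that have at most $s\gamma_\Gamma\mu_j$ components isomorphic to $\Gamma$ for every connected $\Gamma$ with $j$ vertices, $2\le j<k$. For $G\in\cG_n$, let $G^{(k)}$ be the union of the $k$-vertex components of $G$, and define
\[
\cH_n:=\{G^{(k)}:G\in\cG_n\cap\M_n\}.
\]
By Lemma \ref{l:Po}, $G(\X_n,r_n)\in\cG_n$ whp. Since $\cG_n\cap\M_n\subset\cL_n$, the first limit in \eqref{e:local} follows.

Now let $G':=G(\X_n,sr_n)$. As $s^{d(j-1)}>s$ for $j\ge2$, Lemma \ref{l:Po} shows that whp $G'$ has no component with more than $k$ vertices, and has at least $s\gamma_\Gamma\mu_j$ components isomorphic to each $\Gamma$ as above. Suppose this happens, and that $G'$ contains a copy of $G^{(k)}$ for some $G\in\cG_n\cap\M_n$. That copy lies within the $k$-vertex components of $G'$. The remaining components of $G^\circ$ can be mapped to distinct smaller components of $G'$. Hence $G'$ contains a copy of $G^\circ$. Both $G$ and $G'$ have $n$ vertices, so $G'$ contains a copy of $G$, and thus $G'\in\M_n$. This proves the second limit. \qed

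\subsection{Proof of Theorems \ref{t:sharp} and \ref{t:BT}}

All of the preceding arguments apply along subsequences. Every subsequence has a further subsequence along which one of the following holds:
\begin{itemize}
\item[(I)] $\lambda\to\infty$;
\item[(II)] condition \eqref{e:mid}, for some $\Lambda$;
\item[(III)] condition \eqref{e:sparse}, for some $k\ge2$.
\end{itemize}
Indeed, if neither (I) nor (II) can be arranged, then $\kappa$ is bounded along a subsequence, and there $\lambda\le n^{-a}$ eventually for some $a>0$. Thus $\mu_j\to0$ for large $j$. Pass to a further subsequence along which every $\mu_j$ converges in $[0,\infty]$, and let $k$ be the least index with a finite limit. Since $\mu_1=n$, we have $k\ge2$. It therefore suffices to prove both theorems in these three cases.

\begin{proof}[Proof of Theorem \ref{t:sharp}]
We may assume that $s\le3$, and that $p_n(r_n)\ge\eps_1$ for all large $n$, where $0<\eps_1<1/2$.

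In case (I), let $0<\eps\le\eps_1$. Then $\rho_n(\eps)\le r_n$, so \eqref{e:width} gives $\rho_n(1-\eps)\le r_n+O(n^{-1/d})\le sr_n$ for large $n$. As $\eps$ is arbitrary, $p_n(sr_n)\to1$.

In case (II), combine Lemmas \ref{l:boost} and \ref{l:trade}, with $\eta=(s-1)/2$.

In case (III), non-criticality forces $\mu=0$. By Lemma \ref{l:Po}, whp $G(\X_n,r_n)$ lies in $\cG_n$ and has no $k$-vertex component. Since $p_n(r_n)\ge\eps_1$, for large $n$ some such graph belongs to $\M_n$. Then $\cH_n$ contains the graph with no vertices, so every graph has the property $\cL_n$. The second limit in \eqref{e:local} gives $p_n(sr_n)\to1$.

Finally, suppose $(\rho_n)$ is non-critical, and let $s>1$. We have shown that $p_n(s\rho_n)\to1$. If $p_n(\rho_n/s)$ were bounded away from $0$ along a subsequence, then $p_n(\rho_n)$ would tend to $1$ along it, whereas $p_n(\rho_n)=1/2$. Hence $R_n/\rho_n\to1$ in probability.
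\end{proof}

\begin{proof}[Proof of Theorem \ref{t:BT}]
Let $s:=m^{1/d}$. We may assume that $p_n(r_n)$ converges. If the limit is $0$, then \eqref{e:BT} is trivial. If it is positive, then $p_n(sr_n)\to1$ by Theorem \ref{t:sharp}, except possibly in case (III) with $\mu>0$.

In that case take $\cH_n$ and $\cL_n$ from Theorem \ref{t:local}. A vector of non-negative integers, indexed by the types of connected $k$-vertex graphs, describes a disjoint union of such graphs. Let $U_n$ be the increasing set of vectors for which this union contains a copy of a member of $\cH_n$. By Lemma \ref{l:Po}(a) and (c),
\[
\Pr[G(\X_n,ur_n)\in\cL_n]=\Pr[\xi_u\in U_n]+o(1),\qquad u\in\{1,s\}.
\]
Since $s^{d(k-1)}\ge m$, the vector $\xi_s$ stochastically dominates the sum of $m$ independent copies of $\xi_1$. Using both limits in \eqref{e:local}, we conclude that
\begin{align*}
1-p_n(sr_n)&\le\Pr[\xi_s\notin U_n]+o(1)\le\Pr[\xi_1\notin U_n]^m+o(1)\\
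&\le(1-p_n(r_n))^m+o(1).\qedhere
\end{align*}
\end{proof}

\section{Discussion}

The assumption $d\ge2$ is essential at two points. Inequality \eqref{e:entSob} needs $1<d/(d-1)\le2$, and Theorem \ref{t:conc} is false on an interval, where the sample median fluctuates on the scale $n^{-1/2}$. Also, Lemmas \ref{l:trade} and \ref{l:boost} need a value of $\delta$ well separated from both $1/\kappa$ and $\kappa^{-1/d}$, and there is none when $d=1$.

Theorem \ref{t:width} gives the order of the widest window over all properties. We have not determined the widest window among properties with a prescribed value of $\lambda$. For bounded $\lambda$, Theorem \ref{t:sharp} shows that the relative width tends to zero away from the critical scales, but we make no claim about the best rate. Our constants also depend on $d$, so the case of growing dimension is not covered.

\end{document}
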